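\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Sharp spectral concentration for products of Laplace-Beltrami eigenfunctions on smooth surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a smooth closed surface with curvature at least $-\kappa^2$ and diameter at most $D$, and let $\phi,\psi$ be eigenfunctions with eigenvalues $\la^2,\mu^2$. We show that all but a rapidly decaying fraction of the $L^2$ mass of $\phi\psi$ lies at frequencies below $(\cosh(\kappa D/2)+\eps)(\la+\mu)$, even when $\phi\psi$ is exponentially small. The constant $\cosh(\kappa D/2)$ is optimal. We also find the optimal exponential lower bound for $\|\phi\psi\|_{L^2}$. For any number of factors, with frequencies adding up to $\La$, we prove concentration below $C\La\log\La$. Concentration relative to the norm of the product was previously known for real-analytic metrics, with an unspecified constant. The main tool is a two-point maximum principle on $M\times M$, which replaces holomorphic extension.
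\end{abstract}

\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a closed connected Riemannian manifold, and let $\phi,\psi$ be real, nonconstant, $L^2$-normalized eigenfunctions with frequencies $\la,\mu$:
$$-\Delta_g\phi=\la^2\phi,\qquad -\Delta_g\psi=\mu^2\psi,\qquad \La:=\la+\mu .$$
Write $\Pi_{\le\tau}$ and $\Pi_{>\tau}$ for the spectral projectors of $\sqrt{-\Delta_g}$. On flat tori and round spheres, eigenfunctions are polynomials and $\Pi_{>\La}(\phi\psi)=0$. This paper is about what remains of this fact for a general metric: up to which frequency must one expand $\phi\psi$ in order to recover it with a small relative error?

For real-analytic metrics, the Fourier coefficients of a fixed product decay exponentially. The rate was studied by Sarnak \cite{Sarnak} and Bernstein and Reznikov \cite{BR} in constant negative curvature, and by Zelditch \cite{Zelditch} in general. For smooth metrics, Lu, Sogge and Steinerberger \cite{LSS} showed that the tail beyond $\La^{1+\eps}$ is $O(\La^{-\infty})$. Wyman \cite{Wyman} obtained rapid decay once the three frequencies violate the triangle inequality by a fixed factor; see \cite{WXZ} for more factors.

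These are bounds on the absolute error. A product of eigenfunctions can be exponentially small in $\La$, and then an error $O(\La^{-\infty})$ may be far larger than the product itself. Charron and Pagano \cite{CP} overcame this difficulty for real-analytic metrics. They proved that $99\%$ of the mass of a product of $n$ eigenfunctions lies below $C(M,n)$ times the sum of the frequencies. Their proof compares an exponential upper bound for the tail with an exponential lower bound for the product.

That argument is not available for any other metric. Indeed, Greilhuber and Speciel \cite{GS} recently proved that uniform exponential decay of triple products characterizes real-analyticity. We show that on surfaces the concentration nevertheless holds for every smooth metric, and we determine the threshold.

\subsection{Main results}

From now on $M$ is a smooth closed connected surface with Gaussian curvature $K\ge-\kappa^2$, where $\kappa\ge0$, and with diameter at most $D$. Put
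$$\Gamma:=\cosh\frac{\kappa D}{2},\qquad \beta:=\frac{\pi(\Gamma-1)}{2\kappa}\quad(\beta:=0\text{ if }\kappa=0).$$
We call $M$ Anosov if its geodesic flow is Anosov, as is the case when $K<0$.

\begin{theorem}\label{main}
For all $\eps>0$ and $m\ge1$ there is $C$, independent of $\phi$ and $\psi$, such that
\begin{equation}\label{maineq}
\|\Pi_{>\tau}(\phi\psi)\|_{L^2(M)}\le C\tau^{-m}\,\|\phi\psi\|_{L^2(M)}\qquad\text{for all }\tau\ge(\Gamma+\eps)(\la+\mu).
\end{equation}
If $M$ is Anosov, then $\Gamma$ can be replaced by $1$.
\end{theorem}

Thus the Euclidean triangle inequality gives the threshold if $K\ge0$ everywhere or $K<0$ everywhere. In all cases we obtain the two-factor case of \cite[Theorem 1.5]{CP} without analyticity:

\begin{corollary}\label{cor99}
There is $C(M)$ such that $\|\Pi_{\le C\La}(\phi\psi)\|_{L^2}\ge0.99\,\|\phi\psi\|_{L^2}$ for all $\phi,\psi$. Any $C>\Gamma$ works once $\La$ is large enough.
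\end{corollary}

Our second result says how small the product can be. For two factors on a surface, it identifies the exponent in \cite[Lemma 1.3]{CP}.

\begin{theorem}\label{lower}
For every $\eps>0$ there is $c>0$ such that $\|\phi\psi\|_{L^2(M)}\ge c\,e^{-(\beta+\eps)(\la+\mu)}$ for all $\phi,\psi$. If $M$ is Anosov, then $\beta$ can be replaced by $0$.
\end{theorem}

\begin{remark}
If $K\ge0$, the product of two eigenfunctions is therefore never exponentially small. This is an analogue of Frankel's theorem \cite{Frankel} that two closed geodesics on a positively curved surface meet. It fails for three factors on $\mathbb S^2$ \cite[Remark 1.4]{CP}. It also fails for the two factors $\Re z^k$ and $\Re w^k$ on $\mathbb S^3\subset\C^2$, whose product is at most $2^{-k}$.
\end{remark}

Neither $\Gamma$ nor $\beta$ can be lowered in these two theorems, even among real-analytic metrics.

\begin{theorem}\label{sharp}
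Let $\kappa,D,\eps>0$. There is a real-analytic metric on the torus, with $K\ge-\kappa^2$ and diameter at most $D$, and a sequence of pairs $\phi,\psi$ with $\la=\mu\to\infty$, such that
$$\|\Pi_{>(\Gamma-\eps)\La}(\phi\psi)\|_{L^2}\ge c\La^{-4}\|\phi\psi\|_{L^2},\qquad \|\phi\psi\|_{L^2}\le e^{-(\beta-\eps)\La}.$$
\end{theorem}

Theorems \ref{main} and \ref{lower} both come from one pointwise inequality. For $\Xi\ge\La$, let $H(\Xi)$ be the number $p\ge0$ with $\sqrt{p^2+\la^2}+\sqrt{p^2+\mu^2}=\Xi$. Explicitly,
\begin{equation}\label{heron}
H(\Xi)^2=\Big(\frac{\Xi^2+\la^2-\mu^2}{2\Xi}\Big)^2-\la^2=\frac{(\Xi^2-\La^2)(\Xi^2-(\la-\mu)^2)}{4\Xi^2}\le\frac{\Xi^2-\La^2}{4}.
\end{equation}
By Heron's formula, $iH(\Xi)$ is the height of the impossible triangle with base $\Xi$ and sides $\la,\mu$.

\begin{theorem}\label{twopoint}
For every $\eps>0$ there is $C$ such that, for all $\phi,\psi$ and all $x,y\in M$,
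\begin{equation}\label{twopointeq}
|\phi(x)\psi(y)|\le C\,\|\phi\psi\|_{L^\infty(M)}\exp\int_0^{d(x,y)}H\Big(\frac{(\Gamma+\eps)\La}{\cosh(\kappa r/2)}\Big)\,dr .
\end{equation}
If $M$ is Anosov, this holds with $\kappa=0$ and $\Gamma=1$.
\end{theorem}

Our last result treats any number of factors, at the cost of one logarithm.

\begin{theorem}\label{many}
Let $f=\phi_1\cdots\phi_n$ be a product of real nonconstant eigenfunctions on $M$ with frequencies $\la_1,\dots,\la_n$. Put $\La=\sum\la_j$ and $L=\La\log(2+\La)$. For all $m\ge1$ and $1\le p\le\infty$,
$$\|\nabla^mf\|_{L^p(M)}\le C(M,n,m)\,L^m\|f\|_{L^p(M)} .$$
In particular, $\|\Pi_{\le CL}f\|_{L^2}\ge0.99\,\|f\|_{L^2}$ for some $C=C(M,n)$.
\end{theorem}

We do not know whether the logarithm is needed when $n\ge3$.

Our method uses no extension of the metric. The conformal structure of a smooth surface is analytic, so near its diagonal $M\times M$ can play the role of a complexification of $M$. Inequality \eqref{twopointeq} is a Bernstein--Walsh inequality there. We prove it by maximizing $|\phi(x)\psi(y)|e^{-\omega(d(x,y))}$ for a suitable concave $\omega$. Doubling the variables with a concave modulus is the method of Ishii and Lions \cite{IL}. Its geometric forms include the mirror coupling of Kendall \cite{Kendall} and the estimates of Andrews and Clutterbuck \cite{AC}. The difficulty here is that eigenfunctions oscillate and satisfy no maximum principle. We remove the oscillation with Faddeev's Green function \cite{Faddeev} and apply the maximum principle to the amplitudes.

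Theorem \ref{many} uses subharmonic limits of normalized logarithms of eigenfunctions. Such limits appear in the recent work on nodal length that began with \cite{OAI}; see for instance \cite[Section 5]{pLap}. We claim no novelty for that ingredient (Lemma \ref{subh}), but we include a short proof.

\section{Definitions and notation}

\subsection{Constants}
The constants $c,C>0$ may depend on $(M,g)$ and on fixed parameters such as $\kappa,D,\eps,m,n$. They never depend on the eigenfunctions. When $\La$ is bounded, the factors range over finitely many finite-dimensional spaces, and their product is nonzero by unique continuation. Theorems \ref{main}, \ref{lower}, \ref{twopoint} and \ref{many} then hold by compactness. We therefore always assume that $\La$ is large.

\subsection{Charts}
We write $B_r$ for the disc of radius $r$ about $0\in\R^2$, and $\Delta$ for the Euclidean Laplacian. Every point of $M$ is the center of an isothermal chart $B_3$, in which $g=\rho^2|dx|^2$. We choose these charts so that $\log\rho$ and each of its derivatives are bounded uniformly in the point. In such a chart, $\Delta\phi+\la^2\rho^2\phi=0$.

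\subsection{Local estimates}
If $t\le1$ and $\la t\le A$, interior elliptic estimates give
\begin{equation}\label{interior}
|\nabla^m\phi(x)|\le C_{m,A}\,t^{-m}\sup_{B(x,t)}|\phi| .
\end{equation}
In \eqref{interior} and in the next lemma, the balls can be geodesic balls or discs in one of our charts.

\begin{lemma}\label{overlap}
Given $n$ and $A$, there are $c,t_0>0$ with the following property. Suppose that $t\le t_0$, and that $\la_jt\le A$ and $\sup_{B(x,2t)}|\phi_j|\le A\sup_{B(x,t)}|\phi_j|$ for $j\le n$. Then
$$t^{-2}\int_{B(x,t)}|\phi_1\cdots\phi_n|\ge c\prod_{j\le n}\sup_{B(x,t)}|\phi_j| .$$
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $c,t\to0$. Rescale $B(x,t)$ to unit size and divide each $\phi_j$ by its supremum there. By \eqref{interior}, a subsequence converges locally uniformly in $B_2$ to nonzero solutions of Helmholtz equations with constant coefficients. These limits are real-analytic and their product vanishes on $B_1$, which is impossible.
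\end{proof}

\subsection{Local and global frequencies}\label{calculus}
For $\chi\in C_c^\infty(\R)$, the operator $\chi(-\La^{-2}\Delta_g)$ is a semiclassical pseudodifferential operator \cite[Theorem 14.9]{Zworski}. We use the following standard consequence.

Let $u_\La$ be bounded in $L^2(M)$, and let $0\le\tau_1\le\tau_2$. Suppose that every point has a chart, a cutoff $\chi_0$ equal to $1$ near the point, and a compact set $Z\subset\R^2$ such that:
\begin{itemize}
\item $\tau_1\le|\xi|_{g(x)}\le\tau_2$ for $x\in\operatorname{supp}\chi_0$ and $\xi\in Z$;
\item $|\widehat{\chi_0u_\La}(\eta)|\le C_m(\La+|\eta|)^{-m}$ for every $m$ and every $\eta\notin\La Z$.
\end{itemize}
Then, for each $\eps>0$, the part of $u_\La$ with frequencies outside $[(\tau_1-\eps)\La,(\tau_2+\eps)\La]$ is $O(\La^{-\infty})$ in every Sobolev norm.

\section{Proof of Theorem \ref{twopoint}}

\subsection{Outline of the proof}
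Suppose that $|\phi(x)\psi(y)|e^{-\omega(d(x,y))}$ is maximal at two points that are many wavelengths apart. Near each point, the corresponding eigenfunction is then dominated by a real exponential. In Section \ref{secamp} we show that such a function is close to a complex plane wave times a holomorphic amplitude. This is where the dimension is used.

In Section \ref{secdist} we record the second variation of the distance. In Section \ref{secmax} we move the two points along mirror-image ellipses and apply the mean value inequality to the product of the amplitudes. This gives a differential inequality for $\omega$, and we choose $\omega$ to violate it. So the maximum is attained within a bounded number of wavelengths of the diagonal, where Lemma \ref{overlap} applies.

\subsection{The holomorphic amplitude}\label{secamp}

\begin{lemma}\label{amplitude}
Let $A\ge1$, $T\ge10$, $T\le S\le AT$ and $0\le\delta\le1$. Put $\alpha=T/S$. Let $v\in C^2(B_3)$ be real, with
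$$|v|\le A,\qquad|\nabla v|\le AT,\qquad|\Delta v+2T\partial_1v+S^2v|\le\delta T .$$
There is a function $F$ on $B_1$, holomorphic in $X_1+i\alpha X_2$ and bounded by $C=C(A)$, with the following properties, where $\eta=\delta+T^{-2/3}$:
\begin{enumerate}
\item[(i)] $|F(0)|\ge|v(0)|-C\eta$;
\item[(ii)] for each $|X|\le\frac12$ there is $X'$ with $|X'-X|\le\pi/T$ and $|F(X)|\le|v(X')|+C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\mathcal P=\Delta+2T\partial_1+S^2$ has symbol $S^2m(\xi/S)$, where $m(\xi)=1-|\xi|^2+2i\alpha\xi_1$. The only zeros of $m$ are $\pm e_2$, and
$$m(\xi)=m_\pm(\xi)-|\xi\mp e_2|^2,\qquad m_\pm(\xi):=2i\alpha\xi_1\mp2(\xi_2\mp1).$$
Let $b=1/m-1/m_+-1/m_-$. Near $\pm e_2$, the function $b$ is bounded and $|\nabla b|\le C|\xi\mp e_2|^{-1}$. At infinity, $|\nabla b|\le C|\xi|^{-2}$. Hence $\|\nabla b\|_{L^{3/2}}\le C$, uniformly in $\alpha\in[1/A,1]$.

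The inverse Fourier transform of $1/m_+$ is $e^{iX_2}/(4\pi(X_1+i\alpha X_2))$, and that of $1/m_-$ is its complex conjugate. Also $1/m\in L^1+L^2$. So the inverse Fourier transform $k$ of $b$ is locally integrable. By the Hausdorff--Young inequality, $\||X|k\|_{L^3}\le C$. H\"older's inequality then gives $\|k\|_{L^1(B_R)}\le CR^{1/3}$. Therefore $\mathcal P$ has the fundamental solution
$$E(X)=\frac1{2\pi S}\Re\frac{e^{iSX_2}}{X_1+i\alpha X_2}+k(SX),\qquad\|k(S\,\cdot)\|_{L^1(B_4)}\le CS^{-5/3}.$$

Take a real $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. The function $w=[\mathcal P,\chi]v$ is real, vanishes on $B_2$, and satisfies $|w|\le CT$. From $\chi v=E*(w+\chi\mathcal Pv)$ we get, on $B_1$,
$$v=\Re\big(e^{iSX_2}F\big)+O(\eta),\qquad F(X):=\frac1{2\pi S}\int\frac{e^{-iSY_2}\,w(Y)\,dY}{(X_1-Y_1)+i\alpha(X_2-Y_2)} .$$
On $B_1$, the function $F$ is holomorphic in $X_1+i\alpha X_2$ and $|F|+|\nabla F|\le C$. This gives (i). For (ii), shift $X_2$ by at most $\pi/S$ so that $e^{iSX_2'}F(X)$ is real.
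\end{proof}

\subsection{The second variation of the distance}\label{secdist}
Let $\gamma:[0,r]\to M$ be a minimizing unit-speed geodesic from $x_0$ to $y_0$, and let $\mathbf n$ be a parallel unit normal along it. We use the normal coordinates
\begin{equation}\label{coords}
x(X)=\exp_{x_0}\big(-X_1\dot\gamma(0)+X_2\mathbf n(0)\big),\qquad y(Y)=\exp_{y_0}\big(Y_1\dot\gamma(r)+Y_2\mathbf n(r)\big).
\end{equation}
Put
$$I(a,b)=\frac{\kappa(a-b)^2}{\sinh\kappa r}+\kappa\tanh\Big(\frac{\kappa r}2\Big)(a^2+b^2),$$
which is read as $(a-b)^2/r$ if $\kappa=0$.

\begin{lemma}\label{distance}
If $|X|+|Y|\le cr$, then
$$d(x(X),y(Y))\le r+X_1+Y_1+\tfrac12I(X_2,Y_2)+Cr^{-2}(|X|+|Y|)^3 .$$
\end{lemma}

\begin{proof}
Let $Z=l\dot\gamma+J\mathbf n$. Here $l$ is affine with end values $-X_1,Y_1$, and $J''=\kappa^2J$ with end values $X_2,Y_2$. Let $\mathcal L(t)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}(tZ(s))$. The variation formulas give $\mathcal L'(0)=X_1+Y_1$ and
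$$\mathcal L''(0)=\int_0^r(J'^2-KJ^2)\le\int_0^r(J'^2+\kappa^2J^2)=I(X_2,Y_2).$$
The speed of the curve is a smooth function of $(\gamma,\dot\gamma,tZ,tZ')$ as long as $tZ$ and $tZ'$ are small. Since $|Z|+|Z'|\le C(|X|+|Y|)/r$, we get $|\mathcal L'''|\le Cr^{-2}(|X|+|Y|)^3$ on $[0,1]$. The distance is at most $\mathcal L(1)$.
\end{proof}

The lemma is only an upper bound, and it remains valid when $y_0$ is a cut point of $x_0$.

\subsection{The maximum principle}\label{secmax}
Fix $0<D_0<D_1$, $\Gamma_1>\cosh(\kappa D_1/2)$ and $\eps_1>0$. For $r\ge0$ define
$$\Xi(r)=\frac{\Gamma_1\La\,\exp\big(\eps_1(1+\La r)^{-1/4}\big)}{\cosh\big(\kappa\min(r,D_1)/2\big)},\qquad p(r)=H(\Xi(r)),\qquad\omega(r)=\int_0^rp .$$
The ratio $\Xi/\La$ stays in a compact subset of $(1,\infty)$. By \eqref{heron}, uniformly in $\la$ and $\mu$,
\begin{equation}\label{pbounds}
c\La\le p\le C\La\ \text{ on }[0,\infty),\qquad r|p'|+r^2|p''|\le C\La\ \text{ on }(0,D_1).
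\end{equation}

\begin{proposition}\label{maxprinciple}
Suppose that $|\phi(x)\psi(y)|e^{-\omega(d(x,y))}$ attains its maximum over $M\times M$ at a pair $(x_0,y_0)$ with $d(x_0,y_0)\le D_0$. Then this maximum is at most $C\|\phi\psi\|_{L^\infty}$.
\end{proposition}

\begin{proof}
Put $r=d(x_0,y_0)$ and $N=\La r$. In Steps 1--3 we show that $N$ is bounded, so we may assume there that it is large. Let
$$\sigma=\sqrt{r/\La}=rN^{-1/2},\qquad T=p(r)\sigma\asymp N^{1/2}.$$
Below, $p,p',\Xi,\Xi'$ are evaluated at $r$.

\smallskip
\emph{Step 1: Rescaling.} In the coordinates \eqref{coords}, define on $B_4$
$$v_1(X)=e^{-TX_1}\frac{\phi(x(\sigma X))}{\phi(x_0)},\qquad v_2(Y)=e^{-TY_1}\frac{\psi(y(\sigma Y))}{\psi(y_0)} .$$
The function $\omega$ is increasing, and $\La\sigma^3r^{-2}=N^{-1/2}$. So maximality, Lemma \ref{distance} and Taylor's formula with \eqref{pbounds} give
\begin{equation}\label{touch}
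|v_1(X)v_2(Y)|\le e^{Q(X,Y)+CN^{-1/2}},\qquad Q:=\frac{\sigma^2}2\big(p\,I(X_2,Y_2)+p'\,(X_1+Y_1)^2\big).
\end{equation}
The coefficients of $Q$ are bounded. Taking $Y=0$ or $X=0$ shows that $|v_1|,|v_2|\le C$ on $B_4$.

By \eqref{interior} at scale $1/\La$, we have $|\nabla^j(e^{TX_1}v_1)|\le CT^je^{TX_1}$ on $B_3$ for $j\le2$. In normal coordinates, $\Delta_g=\Delta+O(|x|^2)\nabla^2+O(|x|)\nabla$. Since $\sigma T\le Cr\le C$, it follows that on $B_3$
$$|\nabla v_1|\le CT,\qquad|\Delta v_1+2T\partial_1v_1+(T^2+\sigma^2\la^2)v_1|\le C\sigma^2T^2\le C .$$
The same holds for $v_2$, with $\mu$ in place of $\la$.

\smallskip
\emph{Step 2: The mean value inequality.} Apply Lemma \ref{amplitude} to $v_1$ and $v_2$, with $\delta=C/T$ and
$$\alpha_1=\frac p{\sqrt{p^2+\la^2}},\qquad\alpha_2=\frac p{\sqrt{p^2+\mu^2}} .$$
Call the amplitudes $F_1,F_2$. We use (i), and we use (ii) separately in $X$ and in $Y$. Together with \eqref{touch}, this gives
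$$\log|F_1(0)F_2(0)|\ge-CN^{-1/3},\qquad\log|F_1(X)F_2(Y)|\le Q(X,Y)+CN^{-1/3}\quad\big(|X|,|Y|\le\tfrac12\big).$$
The function $s+it\mapsto F_1(\alpha_1s,t)F_2(\alpha_2s,t)$ is holomorphic, so the logarithm of its modulus is subharmonic. Averaging over $|s+it|=\frac12$, we obtain
\begin{equation}\label{diffineq}
\sigma^2\Big(2\kappa\tanh\Big(\frac{\kappa r}2\Big)p+(\alpha_1+\alpha_2)^2p'\Big)\ge-CN^{-1/3}.
\end{equation}

\smallskip
\emph{Step 3: The bound on $N$.} Differentiating the definition of $H$ gives $\Xi'=(\alpha_1+\alpha_2)p'$. The inequality between harmonic and arithmetic means gives $\alpha_1+\alpha_2\ge4p/\Xi$. As $\Xi'<0$,
$$(\alpha_1+\alpha_2)^2p'\le4p\,\frac{\Xi'}\Xi=-2\kappa\tanh\Big(\frac{\kappa r}2\Big)p-\eps_1p\La(1+N)^{-5/4}.$$
Since $\sigma^2p\La=pr\ge cN$, inequality \eqref{diffineq} yields $c\,\eps_1N^{-1/4}\le CN^{-1/3}$. Hence $N\le N_0$ for a constant $N_0$.

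\smallskip
\emph{Step 4: Near the diagonal.} The function $\omega$ is $C\La$-Lipschitz. So maximality gives
$$|\phi(x)|\le|\phi(x_0)|e^{C\La d(x,x_0)},\qquad|\psi(y)|\le|\psi(y_0)|e^{C\La d(y,y_0)} .$$
Both $x_0$ and $y_0$ lie in $B(x_0,t)$ for $t=(N_0+1)/\La$. Lemma \ref{overlap} therefore applies to this ball, and it gives $|\phi(x_0)\psi(y_0)|\le C\|\phi\psi\|_{L^\infty}$.
\end{proof}

\subsection{The final step}

\begin{proof}[Proof of Theorem \ref{twopoint}]
Take $D_0=D$, and choose $D_1,\Gamma_1,\eps_1$ with $e^{\eps_1}\Gamma_1\le\Gamma+\eps$. The hypothesis of Proposition \ref{maxprinciple} holds automatically. Since $H$ is increasing, \eqref{twopointeq} follows.

Now let $M$ be Anosov. Dyatlov, Jin and Nonnenmacher \cite{DJN} proved that for each nonempty open $\Omega\subset M$, all normalized eigenfunctions satisfy $\|\phi\|_{L^2(\Omega)}\ge c_\Omega>0$. Choose $D_0<D_1$ small, and then $\Gamma_1,\eps_1$, so that $e^{\eps_1}\Gamma_1\le1+\eps$. Taking for $\Omega$ a ball of radius $D_0/4$, we see that the maximum in Proposition \ref{maxprinciple} is at least $ce^{-\omega(D_0/2)}$. Pairs with $d(x,y)\ge D_0$ give at most $C\La^2e^{-\omega(D_0)}$, by the elliptic bound $\|\phi\|_{L^\infty}\le C\la$. For large $\La$ this is smaller, by \eqref{pbounds}. So the proposition applies, and $p\le H((1+\eps)\La)$.
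\end{proof}

\section{Concentration and the lower bound}

We now pass from Theorem \ref{twopoint} to the Fourier coefficients of $f=\phi\psi$. The following proposition loses nothing in the constant.

\begin{proposition}\label{fourier}
Let $\Gamma_3>\Gamma_2>1$. Consider a family of pairs $\phi,\psi$ which satisfy, with a uniform constant,
\begin{equation}\label{linear}
|\phi(x)\psi(y)|\le C\|f\|_{L^\infty}\,e^{H(\Gamma_2\La)d(x,y)} .
\end{equation}
Then $\|f\|_{L^\infty}\le C\La\|f\|_{L^2}$, and $\|\Pi_{>\Gamma_3\La}f\|_{H^m}\le C_m\La^{-m}\|f\|_{L^2}$ for every $m$.
\end{proposition}

\begin{proof}
Rescale $\phi$ so that $\|f\|_{L^\infty}=1$, and put $P=H(\Gamma_2\La)/\La\le\Gamma_2/2$. Applying \eqref{interior} to each factor in \eqref{linear} gives
\begin{equation}\label{derivs}
|\nabla^i\phi(x)|\,|\nabla^j\psi(y)|\le C_{ij}\La^{i+j}e^{P\La d(x,y)} .
\end{equation}
In particular $|\nabla f|\le C\La$. So $|f|\ge\frac12$ on a ball of radius $c/\La$, which proves the first claim.

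\smallskip
\emph{Step 1: Freezing the coefficients.} Put $\delta=\La^{-1/2}$, $a=\la/\La$ and $b=\mu/\La$. In an isothermal chart, consider a disc of radius $\delta$ about a point $x_0$. Use the variable $X=\rho(x_0)\La(x-x_0)$, in which the disc has radius $O(1/\delta)$. On this disc, $\La d(x,y)\le|X-Y|+C$.

Say that a function $w$ on the disc has order $j$ if $|\partial_X^\nu w|\le C_\nu\delta^{j+|\nu|}$ for all multi-indices $\nu$. With $L_a=\Delta_X+a^2$, we have $L_a\phi=q\phi$, where $q=a^2(1-\rho^2/\rho(x_0)^2)$ has order $1$. Moreover,
$$L_a(w\,\partial^\nu\phi)=(\Delta w)\partial^\nu\phi+2\nabla w\cdot\nabla\partial^\nu\phi+w\,\partial^\nu(q\phi).$$
So each application of $L_a$ raises the order of the coefficients by at least one. The same is true for $L_b=\Delta_X+b^2$ and $\psi$.

Let $u=\chi\phi$ and $v=\tilde\chi\psi$, where $\chi,\tilde\chi$ are cutoffs of order $0$ supported in the disc. By \eqref{derivs},
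\begin{equation}\label{iterates}
|\partial^\nu L_a^iu(X)|\,|L_b^jv(Y)|\le C_{\nu ij}\,\delta^{i+j}e^{P|X-Y|}\qquad(X,Y\in\R^2).
\end{equation}

\smallskip
\emph{Step 2: An ordinary differential equation.} Fix $\Gamma'\in(\Gamma_2,\Gamma_3)$. Let $\eta\in\R^2$ have length $\tau\ge\Gamma'$, and rotate the axes so that $\eta=(\tau,0)$. Define
$$G(z)=\int e^{-i\eta\cdot X}u(X+z)v(X)\,dX=e^{i\eta\cdot z}\int e^{-i\eta\cdot X}u(X)v(X-z)\,dX .$$
This function is smooth and compactly supported, and $G(0)=\widehat{uv}(\eta)$. Applying $\mathcal A=\Delta_z+a^2$ to $G$ replaces $u$ by $L_au$. Applying $\mathcal B=(\partial_1-i\tau)^2+\partial_2^2+b^2$ replaces $v$ by $L_bv$.

Put $\xi=(\tau^2+a^2-b^2)/(2\tau)$ and $p=H(\tau\La)/\La$. Then $p^2=\xi^2-a^2$ by \eqref{heron}, and $\mathcal A-\mathcal B=2i\tau(\partial_1-i\xi)$. Consequently,
$$\partial_2^2-p^2=\mathcal A-\frac{\partial_1+i\xi}{2i\tau}\,(\mathcal A-\mathcal B).$$
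All these operators commute, and $|\xi|\le\tau$. Raising the identity to the power $m$ and using \eqref{iterates}, we get
$$|(\partial_2^2-p^2)^mG(z)|\le C_m\delta^{m-2}e^{P|z|},$$
uniformly in $\tau$.

Since $H'\ge\frac12$, we have $p-P\ge(\tau-\Gamma_2)/2\ge c\tau$. On the line $z_1=0$, we invert $\partial_2^2-p^2$ by convolution with $-e^{-p|s|}/(2p)$. For the norm $\sup_se^{-P|s|}|\cdot|$, this convolution has norm at most $1/(p(p-P))$. Hence
\begin{equation}\label{window}
|\widehat{uv}(\eta)|\le C_m\delta^{m-2}|\eta|^{-2m}\qquad(|\eta|\ge\Gamma').
\end{equation}

\smallskip
\emph{Step 3: Summing over the discs.} Let $\chi_0$ be a fixed cutoff supported in a part of the chart so small that $\Gamma'\max\rho<\Gamma_3\min\rho$ there. A partition of unity writes $\chi_0f$ as a sum of $O(\La)$ products $uv$ as above. In the original variable, \eqref{window} gives
$$|\widehat{\chi_0f}(\eta)|\le C_m(\La+|\eta|)^{-m}\qquad\text{for all $m$ and all }|\eta|\ge\Gamma'\La\max\rho .$$
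By Section \ref{calculus}, $\Pi_{>\Gamma_3\La}f=O(\La^{-\infty})$ in every Sobolev norm. Since $\|f\|_{L^2}\ge c/\La$, this proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor99}]
Theorem \ref{twopoint} gives \eqref{linear} with $\Gamma_2=\Gamma+\eps/2$. Take $\Gamma_3=\Gamma+\eps$. For $\tau\ge\Gamma_3\La$ we have $\|\Pi_{>\tau}f\|_{L^2}\le C\tau^{-m}\|\Pi_{>\Gamma_3\La}f\|_{H^m}$, and \eqref{maineq} follows. In the Anosov case, replace $\Gamma$ by $1$ throughout. The corollary follows from \eqref{maineq} with $m=1$, because $\La$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $x,y$ be maximum points of $|\phi|,|\psi|$, so that $|\phi(x)\psi(y)|\ge1/\operatorname{Area}(M)$. By \eqref{twopointeq}, \eqref{heron} and Proposition \ref{fourier}, for every $\eps'>0$,
$$1\le C\La\|f\|_{L^2}\exp\bigg(\frac\La2\int_0^D\Big(\frac{(\Gamma+\eps')^2}{\cosh^2(\kappa r/2)}-1\Big)^{1/2}dr\bigg).$$
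The substitution $\sinh s=\sinh a\,\sin t$ shows that
\begin{equation}\label{action}
\int_0^a\Big(\frac{\cosh^2a}{\cosh^2s}-1\Big)^{1/2}ds=\frac\pi2(\cosh a-1).
\end{equation}
So the coefficient of $\La$ in the exponent tends to $\beta$ as $\eps'\to0$. The factor $C\La$ is absorbed by $e^{\eps\La/2}$. In the Anosov case, use \eqref{twopointeq} with $\kappa=0$ and $\Gamma=1$.
\end{proof}

\section{Optimality}

The example is a thin torus made of two almost hyperbolic collars. The two eigenfunctions are concentrated at opposite ends of the collars, and their product oscillates fastest at the necks.

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1: The metric.} Take $\ell<D$ close to $D$. Let $R_0$ be the $\ell$-periodic function equal to $\cosh(\kappa(s-\ell/2))$ on $[0,\ell]$. Its corners are concave, so $R_0''\le\kappa^2R_0$ as distributions. Let $R$ be a small positive multiple of the convolution of $R_0$ with a narrow Gaussian. Then $R$ is analytic, even and $\ell$-periodic, and $R''\le\kappa^2R$. The maximum principle and Hopf's lemma for the heat equation, applied to the derivative on $(0,\ell/2)$, give $R'<0$ there and $R''(0)<0$. Let
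$$M=\big(\R\times\R/2\pi\mathbb Z\big)\big/\big((s,\vartheta)\sim(s+2\ell,\vartheta+\pi)\big),\qquad g=ds^2+R(s)^2d\vartheta^2 .$$
Then $K=-R''/R\ge-\kappa^2$. The diameter is at most $\ell+\pi R(0)$, which is at most $D$ if the multiple is small. By \eqref{action}, the choices can be made so that
\begin{equation}\label{choices}
\frac{R(0)}{R(\ell/2)}>\Gamma-\eps,\qquad\beta_1:=\int_0^{\ell/2}\Big(\frac{R(0)^2}{R(s)^2}-1\Big)^{1/2}ds>\beta-\eps .
\end{equation}

\smallskip
\emph{Step 2: The eigenfunctions.} For a large odd integer $k$, let $\mathcal L=-R^{-1}\partial_sR\,\partial_s+k^2R^{-2}$ on $L^2([0,\ell],R\,ds)$. Let $a\ge0$ be its normalized ground state with the Neumann condition at $0$ and the Dirichlet condition at $\ell$. Call the eigenvalue $\la^2$.

As a solution on $\R$, the function $a$ is even about $0$ and odd about $\ell$. Hence $a(s+2\ell)=-a(s)$. Put $b(s)=a(s-\ell)=a(\ell-s)$. Then
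$$\phi=a(s)\cos k\vartheta,\qquad\psi=b(s)\cos k\vartheta$$
are eigenfunctions on $M$ of frequency $\la$. Their $L^2$ norms equal $\sqrt{2\pi}$, a constant which we may ignore.

Write $R^{-2}=R(0)^{-2}+w^2s^2+O(s^4)$ near $0$, with $w>0$. The harmonic approximation \cite[Chapter 4]{DS} gives $\la^2=k^2R(0)^{-2}+kw+o(k)$. With the Dirichlet condition at both ends, only odd states of the oscillator occur, and the lowest eigenvalue is $k^2R(0)^{-2}+3kw+o(k)$. So for large $k$, the quadratic form $\mathcal Q$ of $\mathcal L-\la^2$ satisfies $\mathcal Q(u)\ge\|u\|_{L^2}^2$ on $H_0^1(0,\ell)$. It follows that
$$\|u\|_{L^\infty}^2\le C\|u'\|_{L^2}^2\le C\big(\mathcal Q(u)+\la^2\|u\|_{L^2}^2\big)\le Ck^2\mathcal Q(u).$$

\smallskip
\emph{Step 3: The product.} The Wronskian $W=R(ab'-a'b)$ is a positive constant, and $b(0)=a(\ell)=0$. So $ab/W$ is the diagonal of the Dirichlet Green function of $\mathcal L-\la^2$, that is,
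$$\frac{a(s)b(s)}W=\sup_{0\ne u\in H_0^1(0,\ell)}\frac{u(s)^2}{\mathcal Q(u)} .$$
Step 2 bounds the right side from above, and a fixed test function bounds it from below. Since $|ab|$ is $\ell$-periodic, we obtain
\begin{equation}\label{flat}
|ab|\le Ck^2W\ \text{ on }\R,\qquad ab\ge ck^{-2}W\ \text{ on }[\ell/4,3\ell/4].
\end{equation}

We have $\La=2\la\sim2k/R(0)$. Agmon's estimate \cite[Chapter 6]{DS} gives $a(\ell/2)\le e^{-(\beta_1-o(1))\la}$. By \eqref{flat}, $\|\phi\psi\|_{L^2}\le Ck^4a(\ell/2)^2$. With \eqref{choices}, this proves the second inequality of the theorem.

For the first inequality, let $\zeta=\chi(s)\cos2k\vartheta$, where $\chi\ge0$ is a fixed bump function supported very near $\ell/2$. By \eqref{flat},
$$\langle\phi\psi,\zeta\rangle=\frac\pi2\int ab\,\chi R\,ds\ge ck^{-4}\|\phi\psi\|_{L^2}.$$
The covector $2k\,d\vartheta/\La$ has length $R(0)/R(s)+o(1)$. By \eqref{choices} and Section \ref{calculus}, $\|\Pi_{\le(\Gamma-\eps)\La}\zeta\|_{L^2}=O(k^{-\infty})$. Hence $\|\Pi_{>(\Gamma-\eps)\La}(\phi\psi)\|_{L^2}\ge ck^{-4}\|\phi\psi\|_{L^2}$.
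\end{proof}

\section{Products with many factors}

Mirror coupling is specific to two points. To prove Theorem \ref{many}, we instead bound each $\log|\phi_j|$ by an affine function at every scale. Where the product is large, the slope changes by about $\La$ from one scale to the next, and there are $O(\log\La)$ scales.

\subsection{Subharmonic limits}
We say that $U_k$ hypo-converges to $U$ if $\limsup U_k(x_k)\le U(x)$ whenever $x_k\to x$, and if each $x$ admits a sequence $x_k\to x$ with $U_k(x_k)\to U(x)$. Every sequence of functions $B_1\to[-\infty,0]$ has a hypo-convergent subsequence, and the limit is upper semicontinuous \cite[Chapters 6 and 8]{DalMaso}.

\begin{lemma}\label{subh}
Let $N_k\to\infty$. Let $u_k$ be real solutions of $\Delta u_k+V_ku_k=0$ in $B_1$, with $V_k\ge0$ and $\|V_k\|_{C^1}=o(N_k^2)$. Let $l_k$ be affine functions. If $U_k=(\log|u_k|-l_k)/N_k\le0$ hypo-converges to $U$, then $U$ is subharmonic or identically $-\infty$.
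\end{lemma}

\begin{proof}
We may assume that $\nabla l_k/N_k\to q\in\R^2\cup\{\infty\}$. It suffices to show that $\Delta W\ge0$ whenever $W$ is a quadratic polynomial and $U-W$ has a strict finite local maximum, say at $x_0$.

Suppose first that $\nabla W(x_0)\ne-q$. The functions $U_k-W$ attain their maxima over a fixed small disc at points $x_k\to x_0$. The vectors $p_k=N_k\nabla W(x_k)+\nabla l_k$ satisfy $|p_k|\ge cN_k$. Rotate the axes so that $p_k=|p_k|e_1$. Put $\sigma=N_k^{-1/2}$ and $T=\sigma|p_k|\ge cN_k^{1/2}$. On $B_4$,
$$v(X):=e^{-TX_1}\frac{u_k(x_k+\sigma X)}{u_k(x_k)}\qquad\text{satisfies}\qquad|v(X)|\le e^{\frac12D^2W(X,X)} .$$
By interior estimates, Lemma \ref{amplitude} applies with $S^2=T^2+\sigma^2V_k(x_k)$ and $\delta=C\sigma^3\|\nabla V_k\|_{L^\infty}/T$. Here $\delta\to0$ and $\alpha\to1$. Thus $\log|F(0)|\ge-o(1)$, and $\log|F(X)|\le\frac12D^2W(X,X)+o(1)$ for $|X|\le\frac12$. The mean value inequality gives $\Delta W\ge0$.

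For the case $\nabla W(x_0)=-q$, we use a device of Imbert and Silvestre \cite{IS}. Suppose that $\Delta W<0$. Choose orthonormal coordinates centered at $x_0$ in which $D^2W$ is diagonal and $W_{11}<0$. For small $\eps>0$, the function $U-W+\eps|x_1|$ has a local maximum at a nearby point $x'$. Let $\pm$ be the sign of $x_1'$, chosen arbitrarily if $x_1'=0$, and put $W'=W\mp\eps x_1+\eps|x-x'|^2$. Then $U-W'$ has a strict local maximum at $x'$, and $\Delta W'<0$. But $\partial_1W'(x')+q_1=W_{11}x_1'\mp\eps\ne0$. This contradicts the first case.
\end{proof}

\subsection{Affine majorants}
Normalize $\|\phi_j\|_{L^\infty(M)}=1$, and work in one of the isothermal charts $B_3$. Let $h_j(y,r)$ be the least value at $y$ of an affine function that majorizes $\log|\phi_j|$ on the closed disc $\overline B(y,r)$. Since $\log|\phi_j|$ is finite on a dense set, this value is finite and attained. Let $q_j(y,r)$ be the gradient of an optimal affine function.

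The function $h_j$ is nondecreasing in $r$, and $h_j(y,r)\le\sup_{B(y,r)}\log|\phi_j|\le0$. Put $\Sigma=\sum_jh_j$.

\begin{lemma}\label{scales}
There are an absolute constant $\theta\in(0,\frac14]$ and $C=C(M,n)$ such that, for $|y|\le1$ and $0<r\le1$,
\begin{align}
\Sigma(y,\theta r)&\le\tfrac\theta4\,\Sigma(y,r)+\big(1-\tfrac\theta4\big)\sup_{|z-y|\le r/2}\Sigma(z,\theta^2r)+C(1+\La r),\label{three}\\
r\,|q_j(y,\theta r)-q_j(y,r)|&\le C\big(1+\La r+h_j(y,r)-h_j(y,\theta r)\big).\label{slope}
\end{align}
\end{lemma}

\begin{proof}
In both cases we take a sequence of counterexamples with $C=k\to\infty$. We will choose numbers $N_k$ with $N_k/(1+\La r)\to\infty$, and put
$$U_{j,k}(x)=N_k^{-1}\big(\log|\phi_j(y+rx)|-h_j(y,r)-r\,q_j(y,r)\cdot x\big)\le0\qquad(x\in B_1).$$
Along a subsequence, each $U_{j,k}$ hypo-converges to a function $U_j$, and Lemma \ref{subh} applies. Let $h_{j,k}$ be defined from $U_{j,k}$ as $h_j$ was from $\log|\phi_j|$.

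\smallskip
\emph{Proof of \eqref{slope}.} Let $N_k$ be the left side. Then $h_{j,k}(0,\theta)\to0$, so $U_j$ takes the value $0$ somewhere in $\overline B_\theta$. By the strong maximum principle, $U_j\equiv0$. On the other hand, the optimal majorant at scale $\theta r$ gives $U_{j,k}(x)\le e_k\cdot x$ on $B_\theta$, for unit vectors $e_k$. This is a contradiction.

\smallskip
\emph{Proof of \eqref{three}.} Let $N_k=\Sigma(y,r)-\sup_z\Sigma(z,\theta^2r)$. Since $\Sigma(y,\theta r)\le\Sigma(y,r)$, the failure of \eqref{three} gives $N_k\ge k(1+\La r)$. With $b_k=r\sum_jq_j(y,r)/N_k$, we have
\begin{equation}\label{twofacts}
\sum_jh_{j,k}(0,\theta)\ge-1+\tfrac\theta4,\qquad\sum_jh_{j,k}(z,\theta^2)\le-1-b_k\cdot z\quad\big(|z|\le\tfrac12\big).
\end{equation}
By the first inequality, no $U_j$ is identically $-\infty$. So each $U_j$ is subharmonic and finite almost everywhere.

We claim that $U_j(z)\le\liminf_kh_{j,k}(z,\theta^2)$. Consider the optimal majorants of $U_{j,k}$ on $\overline B(z,\theta^2)$, whose values at $z$ are nonpositive. Their slopes are bounded, since otherwise $U_j=-\infty$ on a half-disc. Evaluating them along a sequence $z_k\to z$ with $U_{j,k}(z_k)\to U_j(z)$ proves the claim.

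By the claim and \eqref{twofacts}, $b_k\cdot z$ is bounded above for almost every $z\in B_{1/2}$. So we may assume that $b_k\to b$, and then $\sum_jU_j(z)\le-1-b\cdot z$ on $\overline B_{1/2}$.

Let $P_j$ be the Poisson integral of $U_j$ in $B_{1/2}$. Then $U_j\le P_j\le0$ and $\sum_jP_j(0)\le-1$. Harnack's inequality gives an absolute constant $C_0$ such that
$$U_j(x)\le(1-C_0\theta^2)P_j(0)+\nabla P_j(0)\cdot x\qquad(|x|\le\theta).$$
By hypo-convergence, $U_{j,k}$ satisfies the same bound up to a uniform $o(1)$. Fix $\theta\le\frac14$ with $C_0\theta<\frac14$. Then
$$\limsup_k\sum_jh_{j,k}(0,\theta)\le-1+C_0\theta^2<-1+\tfrac\theta4,$$
which contradicts \eqref{twofacts}.
\end{proof}

\subsection{The iteration}
We use two known lower bounds, both valid for smooth metrics. The first is due to Donnelly and Fefferman \cite{DF}: on every ball of a fixed radius, $\sup|\phi_j|\ge e^{-C\La}$. Apply it to the disc of radius $\frac14$ centered at $y-q/(2|q|)$, where $q=q_j(y,1)$. On that disc $\log|\phi_j|\le-|q|/4$, so
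\begin{equation}\label{start}
|q_j(y,1)|\le C\La\qquad(|y|\le1).
\end{equation}
The second is the bound $\|f\|_{L^2}\ge e^{-C\La}$ of \cite[Lemma 1.3]{CP}. Its proof treats the factors one at a time, so repeated factors are allowed. Our normalization changes it only by a power of $\La$. Since $|f|\le1$, we can fix $A=A(M,n)$ with
\begin{equation}\label{floor}
\|f\|_{L^1(M)}\ge e^{-A\La}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{many}]
Fix $x_*\in M$ and use the chart centered at $x_*$. Put $r_i=\theta^i$. Let $J$ be the first index with $r_J\le1/L$, and put $t=r_J$. Then $t\asymp1/L$ and $\La J\le C/t$. Define
$$w_i(y)=3\log\Big(1+\frac{|y|+r_i}t\Big)+2A\La|y|,\qquad G_i=\max\Big\{-A\La,\ \sup_{|y|\le1}\big(\Sigma(y,r_i)-w_i(y)\big)\Big\}.$$

\smallskip
\emph{Step 1: The heights.} Points with $|y|\ge\frac12$ contribute at most $-A\La$ to the supremum. At the other points we apply \eqref{three} with $r=r_i$. For $|z-y|\le r_i/2$, the numbers $w_i(y)$, $w_{i+1}(y)$ and $w_{i+2}(z)$ differ by at most $C(1+\La r_i)$. Therefore
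$$G_{i+1}\le\tfrac\theta4G_i+\big(1-\tfrac\theta4\big)G_{i+2}+C(1+\La r_i).$$
With $d_i=\max(G_i-G_{i+1},0)$, this gives $d_{i+1}\le\frac\theta2d_i+C(1+\La r_i)$. Also $d_0\le A\La$. By induction $d_i\le C(1+\La r_i)$, so $G_i-G_J\le C(J-i+\La r_i)$ for $i\le J$.

For $|y|\le1$, put $E(y)=G_J+w_J(y)-\Sigma(y,t)\ge0$. Since $w_i-w_J\le C(J-i)$, we obtain
\begin{equation}\label{heights}
0\le h_j(y,r_i)-h_j(y,t)\le\Sigma(y,r_i)-\Sigma(y,t)\le E(y)+C(J-i+\La r_i)\qquad(i\le J).
\end{equation}

\smallskip
\emph{Step 2: The slopes.} Sum \eqref{slope} over the scales, using \eqref{start} and \eqref{heights}. For every $i\le J$,
\begin{equation}\label{slopes}
|q_j(y,r_i)|\le C\La+C\sum_{l<J}\Big(\La+\frac{E(y)+J-l}{r_l}\Big)\le\frac{C(1+E(y))}t .
\end{equation}

\smallskip
\emph{Step 3: The derivatives at $x_*$.} By \eqref{slopes}, for a small constant $c$,
$$\sum_j\sup_{B(0,ct)}\log|\phi_j|\le\Sigma(0,t)+1+E(0)=G_J+1+3\log2 .$$
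Leibniz' rule and \eqref{interior} now give $|\nabla^mf(x_*)|\le CL^me^{G_J}$.

\smallskip
\emph{Step 4: A bound for $G_J$.} If $G_J>-A\La$, choose $y$ with $E(y)\le1$. By \eqref{heights} and \eqref{slopes} with $i=J-1$,
$$\sup_{B(y,2t)}\log|\phi_j|\le h_j(y,t)+C\le\sup_{B(y,t)}\log|\phi_j|+C .$$
Lemma \ref{overlap} then gives
$$e^{G_J}\le e^{1+\Sigma(y,t)-w_J(y)}\le C\Big(1+\frac{|y|}t\Big)^{-3}t^{-2}\int_{B(y,t)}|f| .$$

Whether or not $G_J>-A\La$, Steps 3 and 4 show that for every $x_*\in M$,
$$|\nabla^mf(x_*)|\le CL^m\bigg(\int_M\frac{L^2\,|f(z)|}{(1+L\,d(x_*,z))^3}\,dz+e^{-A\La}\bigg).$$
By Schur's test, the integral operator is bounded on every $L^p(M)$, uniformly in $L$. By \eqref{floor}, $e^{-A\La}\le C\|f\|_{L^p}$. This proves the first assertion. The second follows from $\|\Pi_{>\tau}f\|_{L^2}\le\tau^{-1}\|\nabla f\|_{L^2}$.
\end{proof}

\end{document}
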